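\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem~\ref{thm:planes}}
\newtheorem*{thmB}{Theorem~\ref{thm:linear}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cl}[1]{\overline{\langle #1\rangle}}
\newcommand{\define}[1]{\textbf{#1}}

\title{On strongly aperiodic subshifts of finite type on mapping class groups and higher rank lattices}
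\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We synchronize subshifts of finite type (SFTs) defined on the cosets of rank two abelian subgroups. We deduce that a finitely presented residually finite group admits an SFT which factors onto its profinite completion, provided that some copy of $\ZZ^2$ is joined to each of its conjugates by a chain of copies of $\ZZ^2$ with non-trivial consecutive intersections. We obtain a similar result for finitely generated subgroups of $\GL_d(\ZZ)$ with a wq-normal unipotent copy of $\ZZ^2$. It follows that strongly aperiodic SFTs exist on the mapping class group of every surface of complexity at least two, on $\Out(F_n)$ for every $n\geq 3$, and on every non-uniform lattice in a semisimple Lie group of higher rank. This settles, for these three families, a problem raised by Cohen, Goodman-Strauss and Rieck.
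\end{abstract}

\noindent\textbf{Key words and phrases:} subshifts of finite type, strong aperiodicity, group charts, profinite actions, mapping class groups, arithmetic groups.

\smallskip
\noindent\textbf{MSC2020:} \textit{Primary:} 37B10, 37B51. \textit{Secondary:} 20F65, 22E40, 57K20.

\section{Introduction}

A subshift of finite type (SFT) on a group $G$ is the set of colorings of $G$ which obey a given finite list of local rules. It is strongly aperiodic if it is non-empty and $G$ acts freely on it. The first examples come from the work of Berger~\cite{Berger} on $\ZZ^2$, and deciding which groups carry such an SFT is a basic problem of symbolic dynamics on groups.

Cohen~\cite{Cohen} proved that a finitely generated group with a strongly aperiodic SFT has at most one end. Jeandel~\cite{JeaAp} proved that if it is also recursively presented, then its word problem is decidable. Examples are known on uniform lattices in simple Lie groups of higher rank, by work of Mozes~\cite{Moz97}, and on one-ended hyperbolic groups, by work of Cohen, Goodman-Strauss and Rieck~\cite{CGR}. The introduction of~\cite{CGR} names four families for which existence was unknown: mapping class groups, the groups $\Out(F_n)$, non-uniform lattices in higher rank, and some Coxeter groups.

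The closest later work is that of Barbieri, Sablik and Salo~\cite{BSS} on self-simulable groups. Among other examples, it yields strongly aperiodic SFTs on $\SL_n(\ZZ)$, $\Aut(F_n)$ and $\Out(F_n)$ for $n\geq 5$, on braid groups with at least seven strands, and on certain right-angled Artin groups; see also~\cite{BlotSalo} for graph products. Their construction starts from a direct product of two non-amenable groups and spreads through non-amenable intersections of conjugates. No such product is contained in $\SL_3(\ZZ)$, in $\SL_2(\ZZ[\sqrt2])$ or in the mapping class group of the five-punctured sphere.

In this article we solve the problem completely for the first three families. We start from a copy of $\ZZ^2$, which we call a \define{plane}, and spread through infinite cyclic intersections. We express one step of the construction through the notion of group chart, introduced by Barbieri~\cite{Bar} after ideas of Jeandel~\cite{JeaTL} in order to transfer entropies between groups. A chart partitions a group into copies of another group, in a way which depends on a configuration, so that a subshift can be laid on each copy.

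In Section~\ref{sec:real} we let each coset of a plane store an element of a profinite group which contains $G$, and we compare the elements stored by neighboring cosets. Computing inside cosets of a plane by means of the theorem of~\cite{AS,DRS} and Toeplitz codes is an idea of Barbieri and Sablik~\cite{BS}, for whom the plane is normal. Here two cosets may be close only along a line, and we have no way of aligning their hierarchical structures. We make these structures independent instead, by laying them on Sturmian charts with rationally independent slopes. Kronecker's theorem then forces every level of one structure to meet every level of the other somewhere on the line.

Say that $G$ is \define{plane-connected} if it contains a plane $P$ such that for every $g\in G$ there are planes $P=P_0,P_1,\dots,P_m=g^{-1}Pg$ with $P_{i-1}\cap P_i\neq\{1\}$ for all $i$.

\begin{thmA}
Let $G$ be a finitely presented, residually finite and plane-connected group. The action of $G$ on its profinite completion is a factor of a $G$-SFT. In particular, $G$ admits a strongly aperiodic SFT.
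\end{thmA}

In lattices such as $\SL_2(\ZZ[\sqrt2])$ the comparison has to take place along lines which lie in no plane. We deal with such lines in Section~\ref{sec:linear}. Following Popa~\cite{Popa}, a subgroup $P\leq G$ is \define{wq-normal} if for every subgroup $H$ with $P\leq H\neq G$ there is $g\notin H$ such that $gHg^{-1}\cap H$ is infinite.

\begin{thmB}
Let $G\leq\GL_d(\ZZ)$ be finitely generated. If $G$ contains a wq-normal plane consisting of unipotent matrices, then $G$ admits a strongly aperiodic SFT.
\end{thmB}

Section~\ref{sec:cons} contains the applications. We determine which mapping class groups (Theorem~\ref{thm:mcg}), which groups $\Out(F_n)$ (Theorem~\ref{thm:out}) and which residually finite Artin groups (Corollary~\ref{cor:artin}) admit strongly aperiodic SFTs, and we show that all non-uniform lattices in higher rank do (Theorem~\ref{thm:lattices}).

\section{Preliminaries and notation}

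We write $\ZZ_p$ for the $p$-adic integers, $\nu_p$ for the $p$-adic valuation, and $\nu=\nu_2$.

\subsection{Shift spaces}

For a finite alphabet $\Sigma$, a group $G$ acts on $\Sigma^G$ by $gx(h)=x(hg)$. A \define{$G$-subshift} is a closed invariant subset. It is an \define{SFT} if it has the form $\{x : (gx)|_F\in L \text{ for all } g\in G\}$ with $F\subset G$ finite and $L\subset\Sigma^F$. It is \define{sofic} if it is the image of an SFT under a letter-to-letter map. A \define{factor map} is a continuous equivariant surjection. An SFT which factors onto a non-empty free action is strongly aperiodic.

\begin{theorem}[Cohen~\cite{Cohen}]\label{thm:ends}
A finitely generated group with at least two ends admits no strongly aperiodic SFT.
\end{theorem}

\begin{theorem}[Carroll and Penland~\cite{CP}]\label{thm:CP}
Admitting a strongly aperiodic SFT is a commensurability invariant of finitely generated groups.
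\end{theorem}

\begin{theorem}[Mozes~\cite{Moz89}]\label{thm:mozes}
Let $\tau\colon\Sigma\to\Sigma^{\{0,1\}^2}$ be a substitution. The $\ZZ^2$-subshift of all configurations whose finite patterns each occur in some block $\tau^m(a)$, with $m\in\NN$ and $a\in\Sigma$, is sofic.
\end{theorem}

\subsection{Group charts}

We recall the formalism of~\cite[Section 3.1]{Bar}, which is not affected by the corrigendum to that article. A \define{$G$-chart of $H$} consists of a $G$-subshift $X$ and a continuous map $\gamma\colon H\times X\to G$ such that
\[\gamma(h_1h_2,x)=\gamma(h_1,\gamma(h_2,x)x)\,\gamma(h_2,x).\]
Each $x\in X$ defines an action $h\cdot_xg=\gamma(h,gx)g$ of $H$ on $G$, whose orbits we call \define{leaves}. The chart is \define{free} if all these actions are free.

For an $H$-subshift $Y\subset\Sigma^H$, the \define{embedding} $Y_\gamma[X]$ is the set of pairs $(y,x)\in\Sigma^G\times X$ such that $h\mapsto y(h\cdot_xg)$ belongs to $Y$ for each $g\in G$. It is an SFT when $X$ and $Y$ are. If the chart is free, the leaves can be filled independently with arbitrary configurations of $Y$. When $H\leq G$, $X$ is a point and $\gamma(h,x)=h$, the leaves are the cosets $Hg$ and the embedding is the \define{free extension} $Y^{\uparrow G}$.

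\subsection{Computability}

Consider the inverse limit of a computable sequence of finite sets and surjections, such as $\Sigma^\ZZ$, $\ZZ_p$ or a finite product of these. A subset is \define{effectively open} if it is the union of a computable sequence of clopen sets, and \define{effectively closed} if its complement is effectively open. By compactness, one can enumerate the clopen sets contained in a given effectively open set. Hence a coordinate projection of an effectively closed set is effectively closed.

\begin{theorem}[Aubrun and Sablik~\cite{AS}; Durand, Romashchenko and Shen~\cite{DRS}]\label{thm:DRS}
If $W$ is an effectively closed $\ZZ$-subshift, then the $\ZZ^2$-subshift of all configurations $(i,j)\mapsto w(i)$ with $w\in W$ is sofic.
\end{theorem}

\begin{definition}
A \define{computable envelope} of a finitely generated group $G$ is a profinite group $\Gamma=\varprojlim Q_n$ containing $G$, for which an algorithm computes from $n$ the finite group $Q_n$, the surjection $Q_{n+1}\to Q_n$ and the images in $Q_n$ of the generators of $G$.
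\end{definition}

We do not ask that $G$ be dense in $\Gamma$. The action $G\curvearrowright\Gamma$ by left multiplication is free. If $G$ is finitely presented and residually finite, its profinite completion is a computable envelope. Indeed, one can list the homomorphisms from $G$ to the symmetric group of degree $n$ and let $Q_n$ be the image of their product.

\section{Realization of profinite actions by subshifts of finite type}\label{sec:real}

Throughout this section $G$ is a finitely generated group and $\Gamma$ is a computable envelope of $G$.

\subsection{Rulers and Sturmian charts}

We begin with an SFT which marks the sites where a column and a row of the same $2$-adic level cross.

\begin{lemma}\label{lem:ruler}
There is a $\ZZ^2$-SFT $R$, the \define{ruler}, whose letters carry three bits $\epsilon,\epsilon',\mu$ and which has the following properties. Every configuration has a \define{phase} $(\alpha,\alpha')\in\ZZ_2^2$, meaning that whenever $\alpha+i$ and $\alpha'+j$ are both non-zero,
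\[\epsilon(i,j)=\nu(\alpha+i)\bmod 2,\qquad \epsilon'(i,j)=\nu(\alpha'+j)\bmod 2,\]
\[\mu(i,j)=1\iff\nu(\alpha+i)=\nu(\alpha'+j).\]
Every element of $\ZZ_2^2$ is a phase of some configuration.
\end{lemma}

\begin{proof}
Let $\tau$ send $(\epsilon,\epsilon',\mu)\in\{0,1\}^3$ to the block whose letters at $(0,0),(1,0),(0,1),(1,1)$ are respectively
\[(1-\epsilon,1-\epsilon',\mu),\quad(0,1-\epsilon',0),\quad(1-\epsilon,0,0),\quad(0,0,1).\]
Let $R$ be an SFT cover given by Theorem~\ref{thm:mozes}. By induction, each block $\tau^m(a)$ satisfies the formulas with phase $(0,0)$. Given a configuration, the phases which are valid on a finite window thus form a non-empty closed set, and compactness yields a phase valid everywhere. The set of phases which occur is closed, non-empty and invariant under $\ZZ^2$, so it is all of $\ZZ_2^2$.
\end{proof}

For $w\in\{0,1\}^\ZZ$ define $S_w\colon\ZZ\to\ZZ$ by $S_w(0)=0$ and $S_w(i+1)=S_w(i)+w(i)$. For a computable irrational $\theta\in(0,1)$ consider the subshift of Sturmian type
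\[\mathcal S_\theta=\{w : |S_w(i)-S_w(j)-\theta(i-j)|\leq1\text{ for all }i,j\in\ZZ\}.\]
It is effectively closed and contains $i\mapsto\lfloor\theta(i+1)\rfloor-\lfloor\theta i\rfloor$. Both letters occur with uniformly bounded gaps, so
\[T_w(i)=\min\{j>i : w(j)=w(i)\}\]
is a permutation of $\ZZ$ with bounded displacement and two infinite orbits. The map $S_w$ is a bijection from the orbit $w^{-1}(1)$ to $\ZZ$, and it turns $T_w$ into the translation by $1$.

Suppose that each configuration $z$ of a $\ZZ^2$-subshift carries at $(i,j)$ the bits $w(i)$ and $w'(j)$, for some $w\in\mathcal S_\theta$ and $w'\in\mathcal S_{\theta'}$. Then
\[\gamma((m,m'),z)=(T_w^m(0),T_{w'}^{m'}(0))\]
defines a free $\ZZ^2$-chart of $\ZZ^2$, which we call a \define{Sturmian chart}. It has four leaves. The \define{main leaf} is $\{(i,j) : w(i)=w'(j)=1\}$, and we give it the coordinates $(S_w(i),S_{w'}(j))$.

A \define{$\theta$-clock} is a pair $(w,\alpha)\in\mathcal S_\theta\times\ZZ_2$. An integer $i$ has \define{level} $n\in\NN$ for this clock if $w(i)=1$ and $\nu(\alpha+S_w(i))=n$.

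\begin{lemma}\label{lem:clock}
For every $\theta$-clock and every $n\in\NN$ there is a non-empty open set $O\subset\RR/\ZZ$ such that $i$ has level $n$ whenever $\theta i/2^{n+1}\in O$.
\end{lemma}

\begin{proof}
Let $c=\sup_i(S_w(i)-\theta i)$, so that $S_w(i)\leq\theta i+c\leq S_w(i)+1$ for all $i$. If $\theta i+c\in(m+1-\theta,m+1)$ for an integer $m$, then $S_w(i)=m$ and $S_w(i+1)=m+1$. If in addition $m\equiv2^n-\alpha\pmod{2^{n+1}}$, then $i$ has level $n$. The existence of such an $m$ is a non-empty open condition on $\theta i$ modulo $2^{n+1}$.
\end{proof}

We fix the slopes $\theta_1=1/\sqrt2$, $\theta_1'=1/\sqrt3$, $\theta_2=1/\sqrt5$ and $\theta_2'=1/\sqrt7$.

\begin{definition}
Let $e\in\{1,2\}$. A subset of $\ZZ$ is \define{$e$-large} if it contains
\[\{r\in N\ZZ : (r\lambda\theta_e,\,r\lambda'\theta_e')\in O\}\]
for some $N\geq1$, non-zero rationals $\lambda,\lambda'$ and non-empty open set $O\subset(\RR/\ZZ)^2$.
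\end{definition}

\begin{lemma}\label{lem:meet}
Every $1$-large set meets every $2$-large set.
\end{lemma}

\begin{proof}
We may use the same $N$ for both sets. The numbers $1,N\lambda_1\theta_1,N\lambda_1'\theta_1',N\lambda_2\theta_2,N\lambda_2'\theta_2'$ are linearly independent over $\QQ$. By Kronecker's theorem, the multiples of the vector formed by the last four are dense in $(\RR/\ZZ)^4$.
\end{proof}

\subsection{Storing a profinite coordinate in a plane}

From now on each plane $P\leq G$ comes with a basis $(s,t)$. An element $s^at^b$ is \define{oblique} if $ab\neq0$. Any finitely many non-trivial elements of $P$ are oblique for a suitable basis, for instance $(st^m,st^{m+1})$ with $m$ large.

In the next statement, $\Xi(y)$ should be read as the set of elements of $\Gamma$ which $y$ could be storing. We do not claim yet that there is only one.

\begin{proposition}\label{prop:plane}
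Let $P\leq G$ be a plane with basis $(s,t)$. Let $\mathcal U$ and $\mathcal V$ be finite families of effectively open subsets of $\Gamma$, and suppose that each $V\in\mathcal V$ satisfies $sV=V$ or $tV=V$. There are a $P$-SFT $Y$, whose letters carry bits $b_{U,e}$ and $c_V$ for $U\in\mathcal U$, $e\in\{1,2\}$ and $V\in\mathcal V$, and non-empty sets $\Xi(y)\subset\Gamma$ for $y\in Y$, such that:
\begin{enumerate}[(i)]
\item The set $\{(y,\xi) : \xi\in\Xi(y)\}$ is closed, and $\Xi(py)=p\,\Xi(y)$ for all $p\in P$.
\item Every $\xi\in\Gamma$ lies in $\Xi(y)$ for some $y$ in which, for all $p\in P$, we have $b_{U,e}(p)=1$ only if $p\xi\in U$, and $c_V(p)=1$ only if $p\xi\in V$.
\item If $\Xi(y)$ meets $V\in\mathcal V$, then $c_V(1_P)=1$ in $y$.
\item If $\Xi(y)$ meets $U\in\mathcal U$ and $k\in P$ is oblique, then $\{r\in\ZZ : b_{U,e}(k^r)=1\text{ in }y\}$ is $e$-large.
\end{enumerate}
\end{proposition}

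\begin{proof}
Identify $s^it^j$ with $(i,j)$. Let $A=\cl s\times\Gamma$, where closures are taken in $\Gamma$, and let $s$ act on both coordinates of $A$ by left multiplication. Consider the subsets of $A\times\Gamma$ given by
\[E_U=\{(\sigma,\zeta,\eta) : \sigma\eta\in U\}\quad(U\in\mathcal U),\qquad E_*=\{(\sigma,\zeta,\eta) : \sigma\eta\notin\cl t\zeta\}.\]
They are effectively open, because the images of $\cl s$ and $\cl t$ in each $Q_n$ can be computed. Write each of these sets as $E=\bigcup_{n\in\NN}C_n^E\times D_n^E$, with computable sequences of clopen sets $C_n^E\subset A$ and $D_n^E\subset\Gamma$.

\smallskip
\emph{Columns and rows.} We define a $\ZZ$-subshift $W$ with binary tracks $w_e$, $\pi_e$ and $f_{E,e}$, for $e\in\{1,2\}$ and $E$ as above, and a binary track $c_V$ for each $t$-invariant $V\in\mathcal V$. A sequence belongs to $W$ if $w_e\in\mathcal S_{\theta_e}$ for $e=1,2$ and there is a \emph{witness} $(\alpha_1,\alpha_2,\sigma,\zeta)\in\ZZ_2^2\times A$ such that for all $i\in\ZZ$ and $n\in\NN$:
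\begin{itemize}
\item if $i$ has level $n$ for $(w_e,\alpha_e)$, then $\pi_e(i)=n\bmod2$;
\item if $i$ has level $n$ for $(w_e,\alpha_e)$ and $s^i(\sigma,\zeta)\in C_n^E$, then $f_{E,e}(i)=1$;
\item if $s^i\zeta\in V$, then $c_V(i)=1$.
\end{itemize}
The pairs formed by a sequence and a witness make up an effectively closed set, so its projection $W$ is effectively closed. It is shift invariant, as the shifted sequence has the witness $(\alpha_1+w_1(0),\alpha_2+w_2(0),s\sigma,s\zeta)$ and this operation is invertible.

We define $W'$ in the same way. It has tracks $w_e'\in\mathcal S_{\theta_e'}$, $\pi_e'$, $f_{E,e}'$, and $c_V$ for the remaining $V\in\mathcal V$, which are $s$-invariant. Its witnesses are triples $(\alpha_1',\alpha_2',\eta)\in\ZZ_2^2\times\Gamma$. At position $j$ the two membership conditions are replaced by $t^j\eta\in D_n^E$ and $t^j\eta\in V$.

\smallskip
\emph{The subshift $Y$.} Applying Theorem~\ref{thm:DRS} in both directions, we get a $\ZZ^2$-SFT which displays an arbitrary sequence of $W$ as a function of $i$ and an arbitrary sequence of $W'$ as a function of $j$. It carries two Sturmian charts, given by $(w_e,w_e')$ for $e=1,2$. Embed one copy of the ruler $R$ through each of them, and call its bits $\epsilon_e,\epsilon_e',\mu_e$. The result is an SFT. Set
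\[b_{E,e}(i,j)=w_e(i)\,w_e'(j)\,f_{E,e}(i)\,f_{E,e}'(j)\,\mu_e(i,j),\qquad b_{U,e}=b_{E_U,e}.\]
Let $Y$ be the SFT obtained by adding two local rules:
\begin{enumerate}[(a)]
\item on the main leaf of the $e$-th chart, $\epsilon_e(i,j)=\pi_e(i)$ and $\epsilon_e'(i,j)=\pi_e'(j)$;
\item $b_{E_*,1}(i,j)=0$ everywhere.
\end{enumerate}
Let $\Xi(y)$ be the set of products $\sigma\eta$, over all witnesses of the two sequences displayed by $y$. Since $\sigma$ commutes with $t$, we have $(s^i\sigma)(t^j\eta)=s^it^j\sigma\eta$. Together with compactness, this gives (i).

\smallskip
\emph{Proof of (ii).} Take $\sigma=1$ and $\zeta=\eta=\xi$, and choose four clocks with $\alpha_e,\alpha_e'\notin\ZZ$. Set the bits $\pi,\pi',f,f',c$ to $1$ only where these witnesses require it. Fill the main leaf of the $e$-th chart with a ruler of phase $(\alpha_e,\alpha_e')$, and the other leaves with any rulers. Rule (a) holds.

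If $b_{E,e}(i,j)=1$, then $i$ and $j$ have levels $n$ and $n'$ with $s^i(\sigma,\zeta)\in C_n^E$ and $t^j\eta\in D_{n'}^E$. Moreover $n=n'$, because $\mu_e(i,j)=1$. Thus $(s^i,s^i\xi,t^j\xi)\in E$. This is impossible for $E=E_*$, so rule (b) holds. For $E=E_U$ it says that $s^it^j\xi\in U$. The assertion on $c_V$ follows from the invariance of $V$.

\smallskip
\emph{Proof of (iii) and (iv).} Fix $y\in Y$ and any witnesses for it. We first check that a phase $(\beta,\beta')$ of the ruler on the $e$-th main leaf must equal $(\alpha_e,\alpha_e')$. By (a), the numbers $\nu(\alpha_e+m)$ and $\nu(\beta+m)$ have the same parity for all $m\in\ZZ$ for which both are finite. If $\nu(\alpha_e-\beta)=n<\infty$, choose $m$ with $\nu(\alpha_e+m)=n+1$. Then $\nu(\beta+m)=n$, a contradiction. The same argument applies to $\beta'$. Hence $\mu_e(i,j)=1$ whenever $i$ and $j$ have the same level for the $e$-th clocks.

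Suppose that $(\sigma,\zeta,\eta)\in C_n^E\times D_n^E$. As these sets are clopen, there is $N\geq1$ with $s^NC_n^E=C_n^E$ and $t^ND_n^E=D_n^E$. Therefore
\begin{equation}\label{eq:lit}
b_{E,e}(i,j)=1\quad\text{whenever $i,j\in N\ZZ$ both have level $n$ for the $e$-th clocks.}
\end{equation}
By Lemma~\ref{lem:clock} such $i$ and $j$ exist. So rule (b) implies $(\sigma,\zeta,\eta)\notin E_*$, and thus $\sigma\eta\in\cl t\zeta\cap\cl s\eta$.

An open set invariant under $t$ is invariant under $\cl t$, since its complement is closed and invariant. The same holds for $s$. Consequently, if $\sigma\eta\in V$, then $\zeta\in V$ when $V$ is $t$-invariant and $\eta\in V$ when $V$ is $s$-invariant. This proves (iii).

Finally, suppose that $\sigma\eta\in U$ and $k=s^at^b$ with $ab\neq0$. Apply~\eqref{eq:lit} to $E=E_U$ and $(i,j)=(ra,rb)$ with $r\in N\ZZ$. Lemma~\ref{lem:clock} then gives (iv), with $\lambda=a/2^{n+1}$ and $\lambda'=b/2^{n+1}$.
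\end{proof}

\subsection{Comparing neighboring cosets}

\begin{definition}
Let $P\leq G$ be a plane with basis $(s,t)$ and let $k\in G$. An effectively open set $U\subset\Gamma$ is \define{visible from $P$ along $k$} if one of the following holds:
\begin{enumerate}
\item $k$ is an oblique element of $P$;
\item $U$ is a finite union of sets $V\cap V'$, where $V,V'$ are effectively open, $sV=V$ and $tV'=V'$.
\end{enumerate}
\end{definition}

\begin{definition}
Let $P,P'\leq G$ be planes and let $g,k\in G$. A \define{test} for $(P,P',g,k)$ is a pair $(U,U')$ of disjoint subsets of $\Gamma$ such that $U$ is visible from $P$ along $k$ and $gU'$ is visible from $P'$ along $gkg^{-1}$. We call $(P,P',g,k)$ a \define{link} if it has a finite set of tests with the following property: for all $\xi\neq\xi'$ in $\Gamma$ there are a test $(U,U')$ in the set and $r\in\ZZ$ such that $k^r\xi\in U$ and $k^r\xi'\in U'$.
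\end{definition}

For $H\leq G$, a map $\xi\colon G\to\Gamma$ is \define{$H$-equivariant} if $\xi(hu)=h\xi(u)$ for all $h\in H$ and $u\in G$. Let $\mathcal P$ be a finite set of planes and $\mathcal L$ a finite set of links between them. A family $(\xi_P)_{P\in\mathcal P}$ of maps $G\to\Gamma$ is \define{coherent} if each $\xi_P$ is $P$-equivariant and, for each $(P,P',g,k)\in\mathcal L$ such that $\xi_P$ is $\langle k\rangle$-equivariant and $\xi_{P'}$ is $\langle gkg^{-1}\rangle$-equivariant, we have
\begin{equation}\label{eq:link}
\xi_{P'}(gu)=g\,\xi_P(u)\quad\text{for all }u\in G.
\end{equation}

\begin{theorem}[synchronization]\label{thm:sync}
Let $P_0\in\mathcal P$ with $P_0\neq G$. Suppose that $\xi_{P_0}$ is $G$-equivariant in every coherent family. Then $G\curvearrowright\Gamma$ is a factor of a $G$-SFT.
\end{theorem}

\begin{proof}
Fix for each link a finite set of tests as in the definition. For $P\in\mathcal P$ apply Proposition~\ref{prop:plane}, with $\mathcal U$ and $\mathcal V$ containing all the sets which appear in the visibility conditions involving $P$. This gives $Y_P$ and $\Xi_P$. For $x=(x_P)\in\prod_PY_P^{\uparrow G}$ and $u\in G$, let $x_{P,u}\in Y_P$ be the configuration $p\mapsto x_P(pu)$.

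A \emph{reading} of $x$ is a family of $P$-equivariant maps $\xi_P\colon G\to\Gamma$ with $\xi_P(u)\in\Xi_P(x_{P,u})$ for all $u$. By (i), readings exist, and they may be chosen independently on each coset of each plane.

Let $U$ be one of our sets visible from $P$ along $k$, and let $e\in\{1,2\}$. We define a bit $\ell_{U,e}$ in the layer $x_P$. In the first case of visibility it is $b_{U,e}$. In the second it is the maximum of $c_Vc_{V'}$ over the sets $V\cap V'$ which make up $U$. We claim that, for every reading,
\begin{equation}\label{eq:large}
\text{$\xi_P$ is $\langle k\rangle$-equivariant and }\xi_P(u)\in U\ \Longrightarrow\ \{r : \ell_{U,e}(k^ru)=1\}\text{ is $e$-large.}
\end{equation}
In the first case this is (iv). In the second case, $U$ is open and $k$ has finite order in each $Q_n$, so there is $N\geq1$ such that $\xi_P(k^ru)=k^r\xi_P(u)\in U$ for all $r\in N\ZZ$. By (iii) the set contains $N\ZZ$, which is $e$-large.

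Let $X\subset\prod_PY_P^{\uparrow G}$ be the SFT defined by the rules
\begin{equation}\label{eq:rule}
\ell_{U,1}(u)\;\ell_{gU',2}(gu)=0\quad\text{for all }u\in G,
\end{equation}
one for each chosen test $(U,U')$ of each link $(P,P',g,k)$. The first bit is read in $x_P$ and the second in $x_{P'}$.

\smallskip
\emph{Every $\xi\in\Gamma$ is realized.} Choose a representative $u$ of each coset $Pu$, and fill that coset with the configuration given by (ii) for $u\xi$. Then $\xi_P(v)=v\xi$ is a reading, and $\ell_{U,e}(v)=1$ only if $v\xi\in U$. A violation of~\eqref{eq:rule} at $v$ would give $v\xi\in U\cap U'=\varnothing$. So this configuration lies in $X$.

\smallskip
\emph{Every reading of every $x\in X$ is coherent.} Suppose that a link satisfies the two equivariance hypotheses, but that $\xi=\xi_P(u)$ differs from $\xi'=g^{-1}\xi_{P'}(gu)$ for some $u$. Take a chosen test and $r_0$ with $k^{r_0}\xi\in U$ and $k^{r_0}\xi'\in U'$, and put $v=k^{r_0}u$. Then
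\[\xi_P(v)=k^{r_0}\xi\in U,\qquad\xi_{P'}(gv)=(gkg^{-1})^{r_0}\xi_{P'}(gu)=gk^{r_0}\xi'\in gU'.\]
By~\eqref{eq:large}, the set $\{r : \ell_{U,1}(k^rv)=1\}$ is $1$-large and the set $\{r : \ell_{gU',2}(gk^rv)=1\}$ is $2$-large. By Lemma~\ref{lem:meet} they have a common element $r$, and~\eqref{eq:rule} fails at $k^rv$.

\smallskip
\emph{The factor map.} By hypothesis, $\xi_{P_0}$ is now $G$-equivariant in every reading of $x\in X$. Fix a reading and $u\notin P_0$. Given $\xi\in\Xi_{P_0}(x_{P_0,1})$, we can modify $\xi_{P_0}$ on the coset $P_0$ alone so that it takes the value $\xi$ at $1$. The result is still a reading, so $\xi=u^{-1}\xi_{P_0}(u)$. Hence $\Xi_{P_0}(x_{P_0,1})$ has a single element $\phi(x)$.

The map $\phi\colon X\to\Gamma$ is onto by the first step. It has a closed graph by (i), so it is continuous. Since $(hx)_{P_0,1}=x_{P_0,h}$, we have $\phi(hx)=\xi_{P_0}(h)=h\phi(x)$ for all $h\in G$.
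\end{proof}

\subsection{Conditions for the existence of links}

Tests are supplied by the following Toeplitz coding.

\begin{lemma}\label{lem:sep}
Let $k\in G$ have infinite order. There are pairwise disjoint effectively open sets $U_1,\dots,U_4\subset\Gamma$ such that for all $\xi\neq\xi'$ there are $r\in\ZZ$ and $a\neq b$ with $k^r\xi\in U_a$ and $k^r\xi'\in U_b$.
\end{lemma}

\begin{proof}
Let $o_n$ be the order of $k$ in $Q_n$. These orders are unbounded. After a computable change of the sequence $(Q_n)$ we may assume that $Q_0$ is trivial and that $d_n=o_{n+1}/o_n>|Q_n|$. Number the elements of $Q_n$ from $1$ to $|Q_n|$.

Choose recursively a set of representatives for the $\langle k\rangle$-orbits in $Q_n$, each set lying above the previous one, and let $T_n\subset\Gamma$ be its preimage. Then $T_0=\Gamma$, each set $I_n(\xi)=\{r : k^r\xi\in T_n\}$ is a residue class modulo $o_n$, and
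\[T_n\setminus T_{n+1}=\bigsqcup_{1\leq i<d_n}k^{io_n}T_{n+1}.\]
For $1\leq i<d_n$ give to $\xi\in k^{io_n}T_{n+1}$ the color $(n\bmod2,\delta)$, where $\delta=1$ if the image of $\xi$ in $Q_n$ has number $i$, and $\delta=0$ otherwise. The four color classes are disjoint and effectively open.

Suppose that $k^r\xi$ and $k^r\xi'$ never lie in two different classes. We show by induction that $I_n(\xi)=I_n(\xi')$. If this holds for $n$ and fails for $n+1$, then $I_{n+1}(\xi)$ and $I_{n+1}(\xi')$ are disjoint. For $r\in I_{n+1}(\xi)\setminus I_{n+2}(\xi)$ we get $k^r\xi\in T_{n+1}\setminus T_{n+2}$ and $k^r\xi'\in T_n\setminus T_{n+1}$, so the colors differ in their first coordinate.

Now fix $n$, take $r\in I_{n+1}(\xi)$, and let $i$ be the number of the image of $k^r\xi$ in $Q_n$. The point $k^{r+io_n}\xi$ has $\delta=1$, and hence so does $k^{r+io_n}\xi'$. Both lie in $k^{io_n}T_{n+1}$, so they have the same image in $Q_n$. Thus $\xi$ and $\xi'$ agree in every $Q_n$, that is, $\xi=\xi'$.
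\end{proof}

\begin{corollary}\label{cor:link}
If $k$ is oblique in $P$ and $gkg^{-1}$ is oblique in $P'$, then $(P,P',g,k)$ is a link.
\end{corollary}

\begin{proof}
Use the tests $(U_a,U_b)$ with $a\neq b$.
\end{proof}

\begin{theorem}\label{thm:planes}
Let $G$ be a finitely presented, residually finite and plane-connected group. The action of $G$ on its profinite completion is a factor of a $G$-SFT. In particular, $G$ admits a strongly aperiodic SFT.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the profinite completion and let $P$ be as in the definition of plane-connectedness. Passing to a subgroup of finite index in $P$, we may assume that $P\neq G$. For each $g$ in a finite generating set choose a chain $P=P_{g,0},\dots,P_{g,m}=g^{-1}Pg$, non-trivial elements $k_{g,i}\in P_{g,i-1}\cap P_{g,i}$, and a non-trivial element $k_g\in g^{-1}Pg$. Let $\mathcal P$ be the set of all these planes, and let $\mathcal L$ consist of the tuples
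\[(P_{g,i-1},P_{g,i},1,k_{g,i})\qquad\text{and}\qquad(g^{-1}Pg,P,g,k_g).\]
We can choose the bases so that Corollary~\ref{cor:link} applies to all of them.

For these links, the equivariance hypotheses preceding~\eqref{eq:link} hold in every coherent family. The links of the first kind give $\xi_{g^{-1}Pg}=\xi_P$. Those of the second kind then give $\xi_P(gu)=g\xi_P(u)$ for every generator $g$ and every $u$. So $\xi_P$ is $G$-equivariant, and Theorem~\ref{thm:sync} applies.
\end{proof}

\section{Links outside the planes: the case $G\leq\GL_d(\ZZ)$}\label{sec:linear}

If no non-trivial power of $k$ lies in $P$, then a line $\langle k\rangle u$ meets each coset of $P$ at most once, and the clocks of these cosets are unrelated. We therefore assign a single level to each coset. This level is read from one $q$-adic coordinate of the stored element, while another coordinate is being compared.

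Let $G\leq\GL_d(\ZZ)$ be finitely generated. Write $\Gamma_p=\GL_d(\ZZ_p)$ and $\Gamma=\Gamma_3\times\Gamma_5\times\Gamma_7$. All of these are computable envelopes of $G$. In the next two lemmas, $P\leq G$ is a plane of unipotent matrices with basis $(s,t)$, and $v\in\ZZ^d$ is a row vector fixed by $P$.

\begin{lemma}\label{lem:levels}
Let $q$ be an odd prime and let $k\in G$ satisfy $k\equiv I\pmod q$ and $vk\neq v$. There is a computable family of $P$-invariant clopen sets $Z_{l,n}\subset\Gamma_q$, for $1\leq l\leq d$ and $n\in\NN$, such that:
\begin{enumerate}
\item for each $l$, the sets $Z_{l,n}$ are pairwise disjoint;
\item for each $\zeta\in\Gamma_q$ there is $l$ such that the orbit $\langle k\rangle\zeta$ meets $Z_{l,n}$ for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=k-I$ and let $\kappa<\infty$ be the least valuation of an entry of $vK$. For $z\in\ZZ_q$ let $[z]$ be the $q$-adic integer obtained by deleting the $\kappa$ lowest digits of $z$, so that $[z+q^\kappa z']=[z]+z'$. Set
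\[Z_{l,n}=\{\zeta\in\Gamma_q : \nu_q([(v\zeta)_l])=n\}.\]
Only the second property needs proof.

As $\zeta$ is invertible over $\ZZ_q$, some entry $(vK\zeta)_l$ has valuation exactly $\kappa$. The entries of $vK^m\zeta$ are divisible by $q^{\kappa+m-1}$ for $m\geq1$. The binomial formula therefore gives, for $r\in\NN$,
\[(vk^r\zeta)_l=(v\zeta)_l+q^\kappa F(r),\qquad F(r)=\sum_{m\geq1}a_m\,q^{m-1}\binom rm,\]
where $a_m\in\ZZ_q$ and $a_1$ is a unit. For $m\geq2$ we have $\nu_q(m!)\leq\frac{m-1}{q-1}<m-1$, so $q^{m-1}\binom rm$ is a polynomial in $r$ with coefficients in $q\ZZ_q$. It follows that $\nu_q(F(r)-F(r'))=\nu_q(r-r')$. Hence $[(vk^r\zeta)_l]=[(v\zeta)_l]+F(r)$ takes every value modulo $q^{n+1}$, including $q^n$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $p,q\in\{3,5,7\}$ be distinct and let $U\subset\Gamma_p$ be effectively open. Let $k\in G$ satisfy $k\equiv I\pmod{105}$, and suppose that $k$ is oblique in $P$ or that $vk\neq v$. There is a set $\widetilde U\subset\{\xi\in\Gamma : \xi_p\in U\}$, visible from $P$ along $k$, with the following property. If $\xi_p\in U$, then there are $m\in\NN$ and $r_0\in\ZZ$ such that
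\[r\equiv0\pmod{p^m}\quad\text{and}\quad r\equiv r_0\pmod{q^m}\qquad\Longrightarrow\qquad k^r\xi\in\widetilde U.\]
\end{lemma}

\begin{proof}
The congruence on $k$ implies that $k^{p^m}\to I$ in $\Gamma_p$ and $k^{q^m}\to I$ in $\Gamma_q$. If $k$ is oblique in $P$, we may thus take $\widetilde U=\{\xi : \xi_p\in U\}$. Assume that $vk\neq v$.

The rational nilpotent matrices $\log s$ and $\log t$ are linearly independent over $\QQ$, hence over $\QQ_p$. So the closures $\exp(\ZZ_p\log s)$ and $\exp(\ZZ_p\log t)$ of $\langle s\rangle$ and $\langle t\rangle$ in $\Gamma_p$ intersect trivially. Let $\zeta\in U$. As $N$ runs through the principal congruence subgroups of $\Gamma_p$, the clopen sets $\langle s\rangle N\zeta\cap\langle t\rangle N\zeta$ decrease to $\{\zeta\}$, and by compactness one of them lies in $U$.

Enumerate the pairs $(C_n,D_n)$ of clopen subsets of $\Gamma_p$ with $sC_n=C_n$, $tD_n=D_n$ and $C_n\cap D_n\subset U$. We have just shown that $U=\bigcup_nC_n\cap D_n$. Using Lemma~\ref{lem:levels}, put
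\[V_l=\bigcup_n\{\xi : \xi_p\in C_n,\ \xi_q\in Z_{l,n}\},\qquad V_l'=\bigcup_n\{\xi : \xi_p\in D_n,\ \xi_q\in Z_{l,n}\}.\]
These sets are effectively open, $sV_l=V_l$ and $tV_l'=V_l'$. So $\widetilde U=\bigcup_lV_l\cap V_l'$ is visible. Since the $Z_{l,n}$ are disjoint for fixed $l$,
\[\widetilde U=\bigcup_{l,n}\{\xi : \xi_p\in C_n\cap D_n,\ \xi_q\in Z_{l,n}\}.\]
If $\xi_p\in U$, choose $n$ with $\xi_p\in C_n\cap D_n$, and then $l$ and $r_0$ with $k^{r_0}\xi_q\in Z_{l,n}$. Both sets are open, so any sufficiently large $m$ works.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $G\leq\GL_d(\ZZ)$ be finitely generated. If $G$ contains a wq-normal plane consisting of unipotent matrices, then $G$ admits a strongly aperiodic SFT.
\end{theorem}

\begin{proof}
Let $P$ be the given plane. If $P=G$ we apply Theorem~\ref{thm:planes}, so assume $P\neq G$.

\smallskip
\emph{The vector $v$.} The Zariski closure $\mathbf U$ of $P$ is a unipotent $\QQ$-group. Its rational points are the exponentials of the rational span of $\log P$, so each of them has a positive power in $P$. By Chevalley's theorem~\cite[5.1]{Borel}, $\mathbf U$ is the stabilizer of a rational line in some representation $\rho$ of $\GL_d$ defined over $\QQ$. Being unipotent, it fixes this line pointwise. The group $\rho(\GL_d(\ZZ))$ preserves a lattice. Replace the given embedding of $G$ by its direct sum with the dual of $\rho$. The plane $P$ is still unipotent, and we obtain a row vector $v\in\ZZ^d$ which is fixed by $P$ and such that every element of $G$ fixing $v$ has a positive power in $P$.

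\smallskip
\emph{A finite chain.} Consider finite sequences $P=H_0\leq H_1\leq\dots\leq H_m$ in which $H_i=\langle H_{i-1},g_i\rangle$ and there is an element $k_i$ of infinite order with
\[k_i\in H_{i-1}\quad\text{and}\quad k_i'=g_ik_ig_i^{-1}\in H_{i-1}.\]
Two lists of pairs $(g_i,k_i)$ can be concatenated, so the groups $H_m$ obtained in this way form a directed family. Let $H$ be their union. If $gHg^{-1}\cap H$ is infinite, it contains an element of infinite order, because $\GL_d(\ZZ)$ is virtually torsion-free. Some sequence can then be extended by $g$, so $g\in H$. By wq-normality $H=G$. As $G$ is finitely generated, there is a sequence with $H_m=G$.

Replacing each $k_i$ by a suitable positive power, we may assume that $k_i\equiv k_i'\equiv I\pmod{105}$, and that each of $k_i,k_i'$ either lies in $P$ or does not fix $v$. Choose a basis of $P$ for which those lying in $P$ are oblique.

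\smallskip
\emph{Each $(P,P,g_i,k_i)$ is a link.} We drop the index $i$. For $p\in\{3,5,7\}$ let $q,q'$ be the two other primes, and let $U_1,\dots,U_4\subset\Gamma_p$ be given by Lemma~\ref{lem:sep} for $k$. Apply Lemma~\ref{lem:shrink} to $U_a$, $k$ and $q$ to get $\widetilde U_a$. Apply it to $gU_b$, $k'$ and $q'$ to get $\widetilde U_b'$. For $a\neq b$ the pair $(\widetilde U_a,g^{-1}\widetilde U_b')$ is a test, since the $p$-coordinates of its members lie in the disjoint sets $U_a$ and $U_b$.

Let $\xi\neq\xi'$ and choose $p$ with $\xi_p\neq\xi_p'$. After multiplying both by a power of $k$, we have $\xi_p\in U_a$ and $\xi_p'\in U_b$ with $a\neq b$. By Lemma~\ref{lem:shrink}, the conditions $k^r\xi\in\widetilde U_a$ and $gk^r\xi'=(k')^rg\xi'\in\widetilde U_b'$ hold as soon as $r$ is divisible by a large power of $p$ and lies in prescribed classes modulo a power of $q$ and a power of $q'$. Such an $r$ exists by the Chinese remainder theorem.

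\smallskip
\emph{Conclusion.} Take $\mathcal P=\{P\}$ with these links, and let $\xi_P$ be coherent. It is $H_0$-equivariant. If it is $H_{i-1}$-equivariant, then~\eqref{eq:link} applies to the $i$-th link and shows that it is $H_i$-equivariant. So it is $G$-equivariant. By Theorem~\ref{thm:sync}, the free action $G\curvearrowright\Gamma$ is a factor of an SFT.
\end{proof}

\section{Consequences}\label{sec:cons}

The following criterion is modelled on the right-angled groups of Ab\'ert, Gelander and Nikolov~\cite{AGN}.

\begin{lemma}\label{lem:crit}
Let $a_1,\dots,a_m\in G$ with $m\geq2$, and join $a_i$ to $a_j$ when $\langle a_i,a_j\rangle$ is a plane. If this graph is connected and the centralizers of the $a_i$ generate $G$, then $G$ is plane-connected.
\end{lemma}

\begin{proof}
Being joined by a chain of planes with non-trivial consecutive intersections is an equivalence relation on planes, and $G$ permutes its classes by conjugation. The planes given by the edges lie in a single class. An element which centralizes $a_i$ sends a plane containing $a_i$ to another such plane, so it preserves this class. Hence all of $G$ does.
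\end{proof}

\subsection{Mapping class groups}

Let $S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures. Its \define{complexity} is $3g-3+n$. We refer to~\cite{FM} for the standard facts used below.

\begin{theorem}\label{thm:mcg}
An infinite mapping class group $\Mod(S_{g,n})$ admits a strongly aperiodic SFT if and only if $3g-3+n\geq2$.
\end{theorem}

\begin{proof}
If $3g-3+n\leq1$ the group is virtually free, and Theorem~\ref{thm:ends} applies. Otherwise the curve graph is connected. The Dehn twists about the two ends of an edge generate a plane, and edges with a common vertex give planes with a common twist. Conjugation permutes these planes, so the group is plane-connected. It is finitely presented and residually finite~\cite{FM,Grossman}, and we conclude by Theorem~\ref{thm:planes}.
\end{proof}

\subsection{Automorphisms of free groups}

\begin{theorem}\label{thm:out}
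Let $n\geq2$. The group $\Out(F_n)$ admits a strongly aperiodic SFT if and only if $n\geq3$. For $n\geq3$ so do $\Aut(F_n)$ and $\GL_n(\ZZ)$.
\end{theorem}

\begin{proof}
The group $\Out(F_2)\cong\GL_2(\ZZ)$ has infinitely many ends. Let $n\geq3$. The three groups are finitely presented, and they are residually finite~\cite{Baumslag,Grossman}. They are generated by the images of the Nielsen automorphisms $\rho_{ij}\colon x_i\mapsto x_ix_j$ and $\lambda_{ij}\colon x_i\mapsto x_jx_i$, together with the inversion of $x_1$, which commutes with $\rho_{23}$.

For distinct $i,j,l$, the pairs $(\rho_{ij},\lambda_{il})$, $(\rho_{ij},\rho_{lj})$ and $(\lambda_{ij},\rho_{lj})$ commute. Each maps to two distinct commuting elementary matrices, so it generates a plane in each of the three groups. The last two kinds of pairs connect all the Nielsen automorphisms with a given second index. The first kind connects different second indices. The result follows from Lemma~\ref{lem:crit} and Theorem~\ref{thm:planes}.
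\end{proof}

\subsection{Artin groups}

Given a finite graph whose edges have labels $m_{ab}\geq2$, its \define{Artin group} is generated by the vertices, with a relation $aba\cdots=bab\cdots$ between words of length $m_{ab}$ for each edge. Strongly aperiodic SFTs on these groups are asked about in~\cite{ABH}.

\begin{corollary}\label{cor:artin}
A non-trivial residually finite Artin group, for instance a right-angled one, admits a strongly aperiodic SFT if and only if its graph is connected and has at least two vertices.
\end{corollary}

\begin{proof}
If the condition fails, the group is $\ZZ$ or a free product of infinite groups, and Theorem~\ref{thm:ends} applies. Suppose that it holds. For each edge, $\langle a,b\rangle$ is the Artin group of that edge~\cite{vdL}, and $z_{ab}=(ab)^{m_{ab}}$ is central in it and has infinite order. Both $\langle a,z_{ab}\rangle$ and $\langle b,z_{ab}\rangle$ are planes. This is clear if $m_{ab}=2$, and otherwise no non-trivial power of $a$ or $b$ is central in $\langle a,b\rangle$. Apply Lemma~\ref{lem:crit} to the vertices and the elements $z_{ab}$, and then Theorem~\ref{thm:planes}.
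\end{proof}

\subsection{Non-uniform lattices in higher rank}

We refer to~\cite{Borel,WM} for algebraic and arithmetic groups. The use of parabolic subgroups in the next proof is standard; compare the proof of thickness of non-uniform lattices in~\cite{BDM}.

\begin{lemma}\label{lem:arith}
Let $\mathbf G\leq\GL_d$ be a connected adjoint $\QQ$-simple $\QQ$-group of $\QQ$-rank at least $1$ and real rank at least $2$. Then $G=\mathbf G(\ZZ)$ contains a wq-normal plane of unipotent matrices.
\end{lemma}

\begin{proof}
Let $\mathbf B$ be a minimal parabolic $\QQ$-subgroup and $\mathbf N\neq1$ its unipotent radical. If $\dim\mathbf N=1$, then $\mathbf G$ acts faithfully on the projective line $\mathbf G/\mathbf B$, which contradicts the hypothesis on the real rank. Thus $\mathbf N(\ZZ)$ is torsion-free nilpotent of Hirsch length at least $2$. It therefore contains a plane $P$ which meets its center non-trivially.

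Let $P\leq H\leq G$, and suppose that $H$ contains every $g$ for which $gHg^{-1}\cap H$ is infinite. We must show that $H=G$. Note that $H$ contains the normalizer in $G$ of each of its infinite subgroups. So it contains $\mathbf N(\ZZ)$, and then $\mathbf B(\ZZ)$. Let $g\in G$.

Suppose that the $\QQ$-rank is $1$. The group $\mathbf B\cap g\mathbf Bg^{-1}$ contains the centralizer of a maximal $\QQ$-split torus $\mathbf S$, by~\cite[20.7]{Borel}. This centralizer has the same real rank as $\mathbf G$. It is an almost direct product $\mathbf S\mathbf M$, where $\mathbf M$ is reductive and anisotropic over $\QQ$. Since $\dim\mathbf S=1$, the group $\mathbf M(\RR)$ is not compact, and so its cocompact lattice $\mathbf M(\ZZ)$ is infinite~\cite{BHC}. This lattice lies in $\mathbf B(\ZZ)\cap g\mathbf B(\ZZ)g^{-1}$. Hence $g\in H$.

Suppose that the $\QQ$-rank is at least $2$. Let $\mathbf B',\mathbf B''$ be minimal parabolic $\QQ$-subgroups which are adjacent chambers of the Tits building. They lie in a common proper parabolic $\QQ$-subgroup. The integer points of its unipotent radical form an infinite subgroup of $\mathbf B'(\ZZ)$ which is normalized by $\mathbf B''(\ZZ)$. So $\mathbf B'(\ZZ)\leq H$ implies $\mathbf B''(\ZZ)\leq H$. Any two chambers are joined by a gallery, and thus $g^{-1}\mathbf B(\ZZ)g\leq H$. Then $gHg^{-1}\cap H$ contains $\mathbf B(\ZZ)$, and again $g\in H$.
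\end{proof}

\begin{theorem}\label{thm:lattices}
Let $L$ be a connected semisimple Lie group with finite center, without compact factors and of real rank at least $2$. Every non-uniform lattice $\Lambda\leq L$ admits a strongly aperiodic SFT.
\end{theorem}

\begin{proof}
Let $Z$ be the intersection of $\Lambda$ with the center of $L$. A strongly aperiodic SFT on $\Lambda/Z$ pulls back to a $\Lambda$-SFT all of whose stabilizers equal $Z$. Its product with the SFT of maps $\Lambda\to Z$ which are injective on each coset of $Z$ is strongly aperiodic. We may therefore assume that $L$ has trivial center, and hence is linear.

If $\Lambda$ is irreducible, then by the arithmeticity theorem of Margulis and the Godement criterion~\cite[Chapter 5]{WM} it is commensurable to a group $\mathbf G(\ZZ)$ as in Lemma~\ref{lem:arith}. This group is finitely generated~\cite{BHC}, and we conclude by Theorems~\ref{thm:linear} and~\ref{thm:CP}.

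If $\Lambda$ is reducible, it is commensurable to a product $\Lambda_1\times\Lambda_2$ of two infinite lattices. These are finitely presented and linear, so they are residually finite and contain elements $a_1,a_2$ of infinite order. Lemma~\ref{lem:crit} applies to $a_1,a_2$, and we conclude by Theorems~\ref{thm:planes} and~\ref{thm:CP}.
\end{proof}

Examples include $\SL_3(\ZZ)$, $\SL_4(\ZZ)$, $\operatorname{Sp}_4(\ZZ)$ and the Hilbert modular groups of totally real fields other than $\QQ$.

\section{Final remarks}

Our results apply to plane-connected Coxeter groups, but they do not settle the fourth family named in~\cite{CGR}. Indeed, in a relatively hyperbolic group a chain of infinite intersections which starts in a peripheral subgroup never leaves it.

\begin{question}
Does every one-ended Coxeter group admit a strongly aperiodic SFT? Does every one-ended non-uniform lattice in rank one?
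\end{question}

Residual finiteness enters through the fact that a whole plane only needs to store one element of $\Gamma$, which evolves periodically in each finite quotient. We do not know how to dispense with it.

\begin{question}
Does every finitely generated group with decidable word problem and a wq-normal plane admit a strongly aperiodic SFT?
\end{question}

\end{document}
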